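# A Stroock–Varadhan theorem for stochastic differential equations driven by fractional Brownian motions

Claude

*Autonomous unpublished manuscript*

We prove weak existence, uniqueness in law and continuous dependence on the coefficients for multidimensional stochastic differential equations driven by a fractional Brownian motion with Hurst parameter $H\in(\frac13,1)$. The diffusion coefficient is uniformly elliptic and Hölder continuous of any order above $\kappa=(1-H)/(2H)$, and the drift is a distribution of any regularity above $-\kappa$. The exponent $\kappa$ is half of what Young and rough path theory require for existence alone. The main tool is a Schauder estimate that needs no generator, obtained by conditioning on both the past and the future increments of the noise. We also show that continuous dependence fails if either exponent is lowered.

## 1. Introduction

This paper is concerned with the well-posedness of the equation

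$$X_t=x+\int_0^t\sigma(X_s)\,\mathrm dB_s+\int_0^t b(X_s)\,\mathrm ds,\qquad t\in[0,1],\tag{1.1}$$

where $X$ takes values in $\mathbb R^d$ and $B$ is an $m$-dimensional fractional Brownian motion (fBM) with Hurst parameter $H$. We ask how much regularity of $\sigma$ and $b$ is needed for (1.1) to determine the law of $X$.

For Itô equations, Girsanov's theorem handles the drift, and the theorem of Stroock and Varadhan [24] handles an elliptic diffusion coefficient that is far from Lipschitz. The latter rests on estimates for the generator, which an fBM does not have. Changes of measure do remain available. Jien and Ma [16] used anticipating Girsanov transformations on the fractional Wiener space to solve Skorokhod equations with random coefficients, and they pointed out that this method is confined to linear diffusion coefficients. Our aim is a counterpart of the Stroock–Varadhan theorem for nonlinear $\sigma$.

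When $\sigma$ is a constant invertible matrix, much is known. For $b$ in the Hölder–Besov space $\mathcal C^\alpha$, strong well-posedness holds if $\alpha>1-\frac1{2H}$ [5, 14], and weak solutions exist if $\alpha>\frac12-\frac1{2H}$ [1, 14]. Butkovsky and Mytnik [3] proved uniqueness in law in the latter range for $H\le\frac12$, and weak uniqueness for $H>\frac12$ is treated in [25]. Pathwise uniqueness can fail for irregular drifts [15].

When $\sigma\in\mathcal C^\gamma$ is not constant, Young and rough path theory give existence for $\gamma>\frac1H-1$ and uniqueness for $\gamma>\frac1H$ [9, 13, 19]. For elliptic $\sigma$ and $H>\frac13$, Matsuda and Mayorcas [20], building on [21], proved pathwise uniqueness for $\gamma>\max\{\frac1{2H},\frac1H-1\}$. Irregular drifts with a smooth elliptic $\sigma$ are studied in [7, 8], with uniqueness under the condition $\alpha>1-\frac1{2H}$. For $H\ne\frac12$, we know of no theorem on uniqueness in law for general elliptic $\sigma$ beyond these ranges of pathwise uniqueness.

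We prove (Theorem 6.2) that for $H\in(\frac13,1)$ and elliptic $\sigma$, equation (1.1) is well posed in law as soon as

$$\sigma\in\mathcal C^{\gamma},\qquad b\in\mathcal C^{\alpha},\qquad \gamma>\kappa,\qquad \alpha>-\kappa,\qquad\text{where }\kappa\triangleq\frac{1-H}{2H}.\tag{1.2}$$

The integral is the continuous extension of the Young or rough integral. Since $\kappa<1$, bounded Lipschitz elliptic coefficients are covered for every $H>\frac13$. For $H>\frac12$, we obtain uniqueness in law for ordinary Young solutions in the whole range $\gamma>\frac1H-1$, with any bounded measurable drift (Corollary 6.3). Theorem 7.1 shows that each exponent in (1.2) is optimal for continuous dependence, the first already when $b=0$ and the second already for additive noise.

The exponent has a simple origin. An oscillation of $\sigma$ with wavelength $r$ and amplitude $r^\gamma$ displaces the solution by $r^{1+\gamma}$ in time $r^{1/H}$. Adding the absolute values of these displacements leads to the classical condition $1+\gamma>1/H$. Their mean, however, is only of order $r^{1+2\gamma}$, and $1+2\gamma>1/H$ means $\gamma>\kappa$.

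For existence we exploit this cancellation in the manner of the stochastic sewing lemma [18] and its shifted version [21]. For uniqueness the cancellation must survive multiplication by a functional of the future, and we need a bound on the derivative of that functional. We obtain both by conditioning on the past and on all future increments, leaving one short increment free. The resulting Schauder estimate (Theorem 5.1) applies to the starting point a freezing argument that Debussche and Romito [10] used for densities.

Unlike [16], we consider deterministic coefficients and do not use the Skorokhod integral. We make no claim about pathwise uniqueness or about $H\le\frac13$.

Section 2 fixes notation and recalls known facts. Section 3 contains the Gaussian estimates, and Section 4 constructs the integrals in (1.1). We prove the Schauder estimate in Section 5, well-posedness in Section 6 and optimality in Section 7.

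## 2. Preliminaries

Let $H\in(\frac13,1)$ and $I=[0,1]$. Note that

$$0<\kappa<1,\qquad \frac1H=1+2\kappa,\qquad H(1+\kappa)=\frac{1+H}2 .$$

We work on a probability space with a complete filtration $\mathbb F=(\mathcal F_t)_{t\in I}$. We write $E_s=E[\,\cdot\,|\mathcal F_s]$ and $X_{s,t}=X_t-X_s$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and $|\cdot|_\infty$ is the supremum norm in the space variable.

We call $B$ an *$\mathbb F$-fBM* if $B_t=\int_0^tK^H(t,s)\,\mathrm dW_s$, where $K^H$ is the usual Volterra kernel and $W$ is an $m$-dimensional $\mathbb F$-Brownian motion. The processes $B$ and $W$ generate the same filtration [11]. For each coordinate and each step function $\varphi$,

$$E\Big|\int\varphi\,\mathrm dB^i\Big|^2=c_H\int_{\mathbb R}|\hat\varphi(\lambda)|^2|\lambda|^{1-2H}\,\mathrm d\lambda .\tag{2.1}$$

We use the following standard facts.

(i) *The rough path* [6, 12]. The iterated integrals of the piecewise linear interpolations of $B$ converge to a process $\mathbb B_{s,t}$, and $(B,\mathbb B)$ is a geometric rough path. The variable $\mathbb B_{s,t}$ is a function of the increments of $B$ on $[s,t]$, and

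$$\mathbb B_{s,t}-\mathbb B_{s,w}-\mathbb B_{w,t}=B_{s,w}\otimes B_{w,t},\qquad \|\mathbb B_{s,t}\|_p\le C_p(t-s)^{2H}.\tag{2.2}$$

(ii) *Smooth coefficients* [12, 13]. If $\sigma,b\in C_b^\infty$, then the rough differential equation (1.1) generates a smooth flow $\Phi_{s,t}$, which is a function of the increments of $B$ on $[s,t]$. It is the Young flow if $H>\frac12$ and the Stratonovich flow if $H=\frac12$. The variables

$$\sup_{s<t,\,y}\frac{|\Phi_{s,t}(y)-y-\sigma(y)B_{s,t}|}{(t-s)^{(1+H)/2}}\qquad\text{and}\qquad\sup_{s\le t,\,y}|\nabla\Phi_{s,t}(y)|\tag{2.3}$$

have moments of all orders. For the first, this is the usual a priori bound, since $\frac{1+H}2<\min\{2H,1\}$. For the second, it is the integrability theorem of Cass, Litterer and Lyons [4]. These moments depend on higher derivatives of the coefficients, and we use only their finiteness.

(iii) *Sewing* ([12], Section 4.2). Suppose that $\Xi_{s,t}$ takes values in a Banach space and that $\|\Xi_{s,w}+\Xi_{w,t}-\Xi_{s,t}\|\le A(t-s)^\mu$ for $s\le w\le t$, with $\mu>1$. Then the Riemann sums of $\Xi$ over $[s,t]$ converge to a limit within $C_\mu A(t-s)^\mu$ of $\Xi_{s,t}$.

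(iv) *Littlewood–Paley blocks* ([2], Chapter 2). Let $\Delta_j$, $j\ge0$, be the dyadic blocks and $S_n=\sum_{j\le n}\Delta_j$. For $j\ge1$, the spectrum of $\Delta_jf$ lies in $2^j\mathcal A$ for a fixed annulus $\mathcal A$. The space $\mathcal C^\alpha$ has norm $|f|_\alpha=\sup_j2^{j\alpha}|\Delta_jf|_\infty$, and it is the usual Hölder space for noninteger $\alpha>0$. We have $|\nabla^k\Delta_jf|_\infty\le C2^{jk}|\Delta_jf|_\infty$. If the spectrum of $f$ lies in $\lambda\mathcal A'$ for an annulus $\mathcal A'$, then ([2], Lemma 2.4)

$$|e^{t\Delta}f|_\infty\le Ce^{-ct\lambda^2}|f|_\infty,\tag{2.4}$$

with constants depending only on $\mathcal A'$.

For $K\ge1$, let $\mathcal E$ be the set of $d\times m$ matrices $a$ with $|a|\le K$ and $aa^*\ge K^{-1}\mathrm{Id}$. Our standing assumption is the following.

**H1.** For some $\delta>0$ and $K\ge1$, the function $\sigma$ takes values in $\mathcal E$ and $|\sigma|_{\kappa+\delta}+|b|_{-\kappa+\delta}\le K$.

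After enlarging $K$, we may assume that $(S_n\sigma,S_nb)$ also satisfies H1 for all large $n$.

We fix $\varepsilon\in(0,\delta/10]$ so small that the numbers

$$\theta\triangleq1-\varepsilon,\qquad\gamma\triangleq\kappa+10\varepsilon,\qquad\mu\triangleq H+\theta H(1+\kappa)$$

satisfy $\gamma<\min\{\theta,2\kappa\}$ and $\mu>1$. This is possible because $H>\frac13$. To the $j$th block we attach a length, its natural time scale and a slightly longer time:

$$r_j\triangleq2^{-j},\qquad h_j\triangleq r_j^{1/H}=r_j^{1+2\kappa},\qquad \ell_j\triangleq r_j^{\theta/H}.$$

Thus $\ell_j^H=r_j^{1-\varepsilon}$ and $1\le\ell_j/h_j\le r_j^{-3\varepsilon}$. Unless stated otherwise, constants depend only on $H,d,m,K,\varepsilon$ and the order of the moment involved.

## 3. Conditioning on the past and the future

For $s<u$, define the anticipating $\sigma$-field

$$\mathcal G_{s,u}\triangleq\mathcal F_s\vee\sigma\{B_{u,v}:v\ge u\}.$$

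The first lemma is a form of two-sided local nondeterminism, and its proof is essentially that of Pitt [23].

**Lemma 3.1.** *Given $\mathcal G_{s,u}$, the increment $B_{s,u}$ is Gaussian with covariance $\varsigma^2\mathrm{Id}$. Here $\varsigma$ is deterministic and $\varsigma\ge c(u-s)^H$, where $c>0$ depends only on $H$.*

**Proof.** The process $B$ is the sum of an $\mathcal F_s$-measurable process and the Gaussian process $\int_s^{t\vee s}K^H(t,v)\,\mathrm dW_v$, which is independent of $\mathcal F_s$. Hence the conditional law is Gaussian, and its covariance is the same as for the natural filtration of $B$. Therefore $\varsigma^2$ is the infimum of (2.1) over step functions $\varphi$ supported in $I$ and equal to $1$ on $(s,u)$.

Let $\chi$ be a fixed smooth bump, rescaled to have support in $(s,u)$ and integral $1$. By Plancherel's identity and the Cauchy–Schwarz inequality,

$$1=\Big|\int\varphi\chi\Big|^2\le C\int|\hat\varphi|^2|\lambda|^{1-2H}\mathrm d\lambda\int|\hat\chi|^2|\lambda|^{2H-1}\mathrm d\lambda .$$

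By scaling, the last integral equals $C(u-s)^{-2H}$. $\square$

**Lemma 3.2.** *Let $j\ge1$, $u-s=\ell_j$ and $z\in\mathbb R^m$. Let $F$ be a bounded random function on $\mathbb R^d$ with spectrum in $2^j\mathcal A$. Assume that $F$, $y\in\mathbb R^d$ and $a\in\mathcal E$ are $\mathcal G_{s,u}$-measurable. Then, for every $N$,*

$$\big|E\big[e^{iz\cdot B_{s,u}}F(y+aB_{s,u})\,\big|\,\mathcal G_{s,u}\big]\big|\le C_N\,r_j^N|F|_\infty,$$

*with $C_N$ uniform for $z$ in bounded sets.*

**Proof.** We may assume that $j$ is large. The function $v\mapsto e^{iz\cdot v}F(y+av)$ on $\mathbb R^m$ has spectrum in $z+2^ja^*\mathcal A$. By ellipticity, this set lies in $2^j\mathcal A'$ for a fixed annulus $\mathcal A'$. Lemma 3.1 and (2.4) then give the bound $C\exp(-cr_j^{-2\varepsilon})|F|_\infty$. $\square$

## 4. Integrals with irregular integrands

In this section, $p\ge2$ and $q\triangleq(1+\varepsilon)p$. Since $\theta q<p$, Hölder's inequality gives a finite $p'$ such that, for all random variables $\xi$ and $G$,

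$$\big\||\xi|^\theta G\big\|_q\le\|\xi\|_p^\theta\,\|G\|_{p'}.\tag{4.1}$$

**Definition 4.1.** *Let $X$ and $X'$ be continuous processes on a subinterval of $I$, with values in $\mathbb R^d$ and $\mathbb R^{d\times m}$, and with $|X'|\le K$. Put $R_{s,t}=X_{s,t}-X'_sB_{s,t}$. We say that $X=(X,X')$ is $p$-controlled if*

$$M_p(X)\triangleq1+\sup_{s<t}\frac{\|R_{s,t}\|_p}{(t-s)^{H(1+\kappa)}}+\sup_{s<t}\frac{\|X'_{s,t}\|_p}{(t-s)^{H\kappa}}<\infty .$$

*It is nondegenerate if, in addition, it is adapted and $X'$ takes values in $\mathcal E$.*

Let $g:\mathbb R^d\to\mathbb R^{d\times m}$ and $f:\mathbb R^d\to\mathbb R^d$ be of class $C_b^\infty$. With the usual contraction of indices, set

$$\Xi^X_{s,t}\triangleq g(X_s)B_{s,t}+\nabla g(X_s)X'_s\mathbb B_{s,t},\qquad
\mathcal I^X_{u,v}(g,f)\triangleq\lim_{|\pi|\to0}\sum_{[s,t]\in\pi}\Xi^X_{s,t}+\int_u^vf(X_s)\,\mathrm ds,$$

where $\pi$ runs over partitions of $[u,v]$. Let $[g]_\theta$ be the $\theta$-Hölder seminorm of $g$. For $\rho\in(0,1]$, put

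$$\mathcal N_\rho(g,f)\triangleq\rho^\theta[g]_\theta+\sum_{k=1}^3\rho^k|\nabla^kg|_\infty+\rho^{2\kappa}\big(|f|_\infty+\rho|\nabla f|_\infty\big).$$

**Lemma 4.2.** *Let $X$ and $Y$ be $p$-controlled, with $M_p(X),M_p(Y)\le M$. The Riemann sums above converge in $L^q$, with error at most $C\mathcal N_1(g,0)M^\theta|\pi|^{\mu-1}$. If $v-u\le\rho^{1/H}$, then*

$$\|\mathcal I^X_{u,v}(g,f)-g(X_u)B_{u,v}\|_q\le C\mathcal N_\rho(g,f)\,\rho\,M^\theta,\tag{4.2}$$

$$\|\mathcal I^X_{u,v}(g,f)-\mathcal I^Y_{u,v}(g,f)\|_q\le C\mathcal N_\rho(g,f)\,\rho\,(\eta+M\rho^\kappa)^\theta,\tag{4.3}$$

*where $\eta=\sup_{s\in[u,v]}(\rho^{-1}\|X_s-Y_s\|_p+\|X'_s-Y'_s\|_p)$. The same holds for random $g$ and $f$, with their norms replaced by deterministic upper bounds.*

**Proof.** We normalize so that $\mathcal N_\rho(g,f)\le1$. For $k=0,1,2$ we then have

$$|\nabla^kg(y)-\nabla^kg(z)|\le C\rho^{-k}(|y-z|/\rho)^\theta,\qquad|f(y)-f(z)|\le C\rho^{-2\kappa}(|y-z|/\rho)^\theta.\tag{4.4}$$

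Let $u\le s\le w\le t\le v$ and $\tau=(t-s)\rho^{-1/H}\le1$. By (2.2),

$$\begin{aligned}\Xi^X_{s,w}+\Xi^X_{w,t}-\Xi^X_{s,t}={}&[g(X_w)-g(X_s)-\nabla g(X_s)X'_sB_{s,w}]B_{w,t}\\&+[\nabla g(X_w)X'_w-\nabla g(X_s)X'_s]\mathbb B_{w,t}.\end{aligned}$$

Write the right-hand side as $P(X_s,X'_s)+Q^X$, where

$$P(y,a)=[g(y+aB_{s,w})-g(y)-\nabla g(y)aB_{s,w}]B_{w,t}+[\nabla g(y+aB_{s,w})-\nabla g(y)]a\mathbb B_{w,t}.$$

By (4.4) and the boundedness of $X'$,

$$|Q^X|\le C(|R_{s,w}|/\rho)^\theta\big(|B_{w,t}|+\rho^{-1}|\mathbb B_{w,t}|\big)+C\rho^{-1}|X'_{s,w}|^\theta|\mathbb B_{w,t}|.$$

Hence (4.1) gives $\|Q^X\|_q\le C\rho(M\rho^\kappa)^\theta\tau^\mu$, and the same bound holds for $Q^Y$.

Next put $\Gamma=\rho^{-2}(|B_{s,w}|^2|B_{w,t}|+|B_{s,w}||\mathbb B_{w,t}|)$. All its $L^{p'}$ norms are $O(\rho\tau^{3H})$, and $3H\ge\mu$. For $|a|,|a'|\le K$, Taylor's formula and (4.4) yield

$$|P(y,a)|\le C\Gamma,\qquad|P(y,a)-P(z,a')|\le C\Gamma\big((|y-z|/\rho)^\theta+|a-a'|^\theta\big).$$

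Thus the sewing lemma applies in $L^q$ to $\Xi^X$, with bound $C\rho M^\theta\tau^\mu$, and to $\Xi^X-\Xi^Y$, with bound $C\rho(\eta+M\rho^\kappa)^\theta\tau^\mu$. Taking $\rho=1$ gives the first assertion.

For (4.2) and (4.3), we also have $\|\Xi^X_{u,v}-g(X_u)B_{u,v}\|_q\le C\rho$ and $\|\Xi^X_{u,v}-\Xi^Y_{u,v}\|_q\le C\rho\eta^\theta$. The integral of $f$ obeys the same two bounds, because $\rho^{-2\kappa}(v-u)\le\rho$. Only pointwise bounds on $g$ and $f$ were used, so they may be random. $\square$

Now let $g\in\mathcal C^\gamma$ and $f\in\mathcal C^{\gamma-2\kappa}$, with $|g|_\gamma+|f|_{\gamma-2\kappa}\le1$. Since $\gamma<\min\{\theta,2\kappa\}$, summing geometric series gives

$$\mathcal N_{r_j}(\Delta_jg,\Delta_jf)+\mathcal N_{r_j}(S_jg,S_jf)\le Cr_j^\gamma.\tag{4.5}$$

Let $X$ be nondegenerate and $p$-controlled, and write $M=M_p(X)$ and $\mathcal I^j=\mathcal I^X(\Delta_jg,\Delta_jf)$. By (4.2),

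$$\|\mathcal I^j_{u,v}\|_q\le CM^\theta r_j^{1+\gamma}\qquad\text{if }v-u\le h_j.\tag{4.6}$$

The next lemma isolates the cancellation described in the introduction.

**Lemma 4.3 (Cancellation).** *Let $j\ge1$, $0\le v-u\le h_j$ and $w=u-\ell_j$, and let $X$ be defined on $[w,v]$. Then $\mathcal I^j_{u,v}=J+J'$, where $J$ and $J'$ are $\mathcal F_v$-measurable and, for every $N$,*

$$\|E[J\,|\,\mathcal G_{w,u}]\|_q\le C_Nr_j^N,\qquad\|J'\|_q\le CM^\theta h_jr_j^{7\varepsilon}.$$

**Proof.** We drop the index $j$ from $r_j$ and $\ell_j$. Put $a=X'_w$, $Y_s=X_w+aB_{w,s}$ and $Y'=a$, and let $J=\mathcal I^Y_{u,v}(\Delta_jg,\Delta_jf)$. For $s\in[u,v]$,

$$r^{-1}\|X_s-Y_s\|_p+\|X'_s-a\|_p\le CM\big(r^{-1}\ell^{H(1+\kappa)}+\ell^{H\kappa}\big)\le CMr^{\kappa-2\varepsilon}.$$

By (4.3) and (4.5), $\|J'\|_q\le CM^\theta r^{1+\gamma+\kappa-3\varepsilon}$. This is the second bound, since $1+\gamma+\kappa=1/H+10\varepsilon$.

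For the first bound, let $\bar g(y)=E[\Delta_jg(X_w+aB_{w,u}+y)\,|\,\mathcal G_{w,u}]$, and define $\bar f$ in the same way. For $u\le s\le t$, the variables $a$, $B_{u,s}$, $B_{s,t}$ and $\mathbb B_{s,t}$ are $\mathcal G_{w,u}$-measurable. Conditioning the Riemann sums therefore gives

$$E[J\,|\,\mathcal G_{w,u}]=\mathcal I^{\bar Y}_{u,v}(\bar g,\bar f),\qquad\bar Y_s=aB_{u,s},\quad\bar Y'=a.$$

By Lemma 3.2, the functions $\bar g,\bar f$ and their first three derivatives are bounded by $C_Nr^N$ for every $N$. The claim follows from (4.2). $\square$

**Proposition 4.4.** *If $j\ge1$ and $t-s\ge h_j$, then*

$$\|\mathcal I^j_{s,t}\|_q\le CM^\theta r_j^{7\varepsilon}(t-s)^{(1+H)/2}.\tag{4.7}$$

*Consequently, for all $g\in\mathcal C^\gamma$ and $f\in\mathcal C^{\gamma-2\kappa}$, the limit $\mathcal I^X_{s,t}(g,f)\triangleq\lim_n\mathcal I^X_{s,t}(S_ng,S_nf)$ exists in $L^q$, and*

$$\|\mathcal I^X_{s,t}(g,f)-g(X_s)B_{s,t}\|_q\le CM^\theta\big(|g|_\gamma+|f|_{\gamma-2\kappa}\big)(t-s)^{(1+H)/2}.\tag{4.8}$$

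**Proof.** Write $r,h,\ell$ for $r_j,h_j,\ell_j$. Divide $[s,t]$ into $N=\lceil(t-s)/h\rceil$ equal intervals $[u_k,u_{k+1}]$, whose length lies in $[h/2,h]$. Put $A_k=\mathcal I^j_{u_k,u_{k+1}}$ and $\nu=\lceil2\ell/h\rceil\le Cr^{-3\varepsilon}$.

For $k\ge\nu$ we have $u_{k-\nu}\le u_k-\ell$, so Lemma 4.3 gives $\|E_{u_{k-\nu}}A_k\|_q\le CM^\theta hr^{7\varepsilon}$. The variables $A_k-E_{u_{k-\nu}}A_k$ are martingale differences along each residue class of $k$ modulo $\nu+1$. We apply Burkholder's inequality and (4.6) to each class, and (4.6) alone to the terms with $k<\nu$. This gives

$$\|\mathcal I^j_{s,t}\|_q\le CM^\theta\big(\nu\sqrt N\,r^{1+\gamma}+Nhr^{7\varepsilon}\big)\le CM^\theta r^{7\varepsilon}\big(r^{1/2}(t-s)^{1/2}+(t-s)\big).$$

Since $r\le(t-s)^H$, (4.7) follows, and with it the existence of the limit.

For (4.8), normalize $(g,f)$ as before and choose $n$ with $r_{n+1}<(t-s)^H\le r_n$. By (4.2) and (4.5),

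$$\|\mathcal I^X_{s,t}(S_ng,S_nf)-S_ng(X_s)B_{s,t}\|_q+\|(g-S_ng)(X_s)B_{s,t}\|_q\le CM^\theta r_n^{1+\gamma}.$$

It remains to add (4.7) over $j>n$. $\square$

For smooth $(g,f)$ the new definition agrees with the old one, by (4.2). By (4.8), any smooth approximation that converges in $\mathcal C^\gamma\times\mathcal C^{\gamma-2\kappa}$ gives the same limit.

**Definition 4.5.** *Assume H1, and let $B$ be an $\mathbb F$-fBM. A continuous adapted process $X$ is a solution on $[s_0,1]$ if*

$$\sup_{s<t}\,(t-s)^{-(1+H)/2}\,\|X_{s,t}-\sigma(X_s)B_{s,t}\|_2<\infty\tag{4.9}$$

*and $X_{s,t}=\mathcal I^X_{s,t}(\sigma,b)$ for all $s<t$, where $X'=\sigma(X)$. A weak solution of (1.1) is a pair $(X,B)$, on some filtered probability space, such that $X$ is a solution on $I$ and $X_0=x$.*

Since $|X'_{s,t}|\le C|X_{s,t}|^\kappa$, condition (4.9) says precisely that $(X,\sigma(X))$ is $2$-controlled, so that the integral is defined. Conditions of this kind also specify the solution class for additive noise [3]. If $\sigma$ and $b$ are smooth, then (2.3) shows that $\Phi_{s_0,\cdot}(\xi)$ is a solution for every $\mathcal F_{s_0}$-measurable $\xi$.

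**Proposition 4.6 (A priori estimate).** *Under H1, every solution satisfies $M_p(X)\le C$ for all $p\ge2$, where $C$ depends only on $p,H,d,m,K,\varepsilon$.*

**Proof.** If $M_p(X)<\infty$, then (4.8) and the bound $|X'_{s,t}|\le C|X_{s,t}|^\kappa$ give

$$M_p(X)\le M_{(1+\varepsilon)p}(X)\le CM_p(X)^\theta .$$

Since $\theta<1$, this bounds $M_2(X)$. Iterating bounds all higher moments. $\square$

## 5. A Schauder estimate for fBM

In this section, $\sigma$ and $b$ belong to $C_b^\infty$ and satisfy H1. Fix a real function $\psi\in C_b^\infty(I\times\mathbb R^d)$ and $\zeta\in C^\infty(I;\mathbb R^m)$. From now on, constants may also depend on $\psi$ and $\zeta$. Define

$$\Theta_{s,t}(y)\triangleq\int_s^t\psi(v,\Phi_{s,v}(y))\,\mathrm dv+\int_s^t\zeta_v\cdot\mathrm dB_v,\qquad U_s(y)\triangleq e^{i\Theta_{s,1}(y)},\qquad V_s(y)\triangleq E_sU_s(y).$$

The function $U_s$ depends only on the increments of $B$ after time $s$. We define $V_s$ through a regular conditional distribution. It is then $C^1$ by (2.3), and $\mathcal F_s$-measurable points may be substituted for $y$. The flow property gives

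$$V_s(y)=E_s\big[e^{i\Theta_{s,u}(y)}V_u(\Phi_{s,u}(y))\big],\qquad s\le u.\tag{5.1}$$

The random field $V$ takes the place of the solution of the backward Kolmogorov equation.

**Theorem 5.1.** *For every $p\ge2$,*

$$\sup_{s\in I}\big\|\,|V_s|_{1+\kappa-5\varepsilon}\big\|_p\le C,$$

*where $C$ depends on $\sigma$ and $b$ only through the constants in H1.*

**Proof.** Let $\Lambda=\sup_s\||\nabla V_s|_\infty\|_p$, which is finite by (2.3). We shall prove that

$$\big\||\Delta_jV_s|_\infty\big\|_p\le C(1+\Lambda^\theta)\,r_j^{1+\kappa-4\varepsilon},\qquad j\ge0.\tag{5.2}$$

Summing (5.2) over $j$ gives $\Lambda\le C\sup_s\||V_s|_{1+\kappa-5\varepsilon}\|_p\le C(1+\Lambda^\theta)$. Hence $\Lambda\le C$, and the theorem follows.

For $j=0$, (5.2) holds because $|V_s|\le1$. Let $j\ge1$, $r=r_j$ and $\ell=\ell_j$, and note that $\ell\le r^{1+\kappa-4\varepsilon}$. If $s+\ell>1$, then $V_s$ is within $C\ell$ of a function that does not depend on $y$, so (5.2) holds again. We therefore assume that $u=s+\ell\le1$.

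Choose an $\mathcal F_s$-measurable point $\xi$ with rational coordinates such that $|\Delta_jV_s|_\infty\le2|\Delta_jV_s(\xi)|$, and put $a=\sigma(\xi)$. For $z\in\mathbb R^d$, let

$$D(z)=\Phi_{s,u}(\xi-z)-(\xi-z)-aB_{s,u}.$$

By Proposition 4.6 and the Hölder continuity of $\sigma$, for every finite $p'$,

$$\|D(z)\|_{p'}\le C\big(\ell^{H(1+\kappa)}+|z|^\kappa\ell^H\big).$$

Integration by parts also gives $\|\Theta_{s,u}(\xi-z)-\zeta_s\cdot B_{s,u}\|_p\le C\ell$. Since $|V_u|\le1$, we have $|V_u(y)-V_u(y')|\le2|\nabla V_u|_\infty^\theta|y-y'|^\theta$. Thus (5.1) and Hölder's inequality yield

$$\begin{aligned}V_s(\xi-z)&=E_s\big[e^{i\zeta_s\cdot B_{s,u}}V_u(\xi-z+aB_{s,u})\big]+\mathcal R(z),\\ \|\mathcal R(z)\|_p&\le C\ell+C\Lambda^\theta\big(\ell^{H(1+\kappa)}+|z|^\kappa\ell^H\big)^\theta.\end{aligned}\tag{5.3}$$

By the tower property, we may replace $V_u$ by $U_u$ in the first line.

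Now integrate (5.3) in $z$ against the convolution kernel of $\Delta_j$, which is a fixed Schwartz function rescaled to length $r$. The term $\mathcal R$ contributes at most $C\ell+C\Lambda^\theta r^{\theta^2(1+\kappa)}$ in $L^p$, and $\theta^2(1+\kappa)\ge1+\kappa-4\varepsilon$. The main term becomes

$$E_s\big[e^{i\zeta_s\cdot B_{s,u}}(\Delta_jU_u)(\xi+aB_{s,u})\big].$$

The function $\Delta_jU_u$ is $\mathcal G_{s,u}$-measurable and bounded by a constant. By Lemma 3.2, this term is $O(r^N)$ for every $N$. This proves (5.2). $\square$

*Remark 5.2.* The proof uses both $U$ and $V$. The function $U$ is unaffected by the free increment $B_{s,u}$, but we have no uniform bound on its derivative. The derivative of $V$ can be bounded, but $V$ depends on that increment through the memory of the fBM. We therefore estimate errors with $V$ and compute cancellations with $U$. The same exchange drives the next proof.

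## 6. Well-posedness of the equation

We return to general coefficients satisfying H1. The following lemma compares an arbitrary weak solution with the smooth equations.

**Lemma 6.1.** *Let $(X,B)$ be a weak solution of (1.1), and put*

$$e_t\triangleq\exp\Big\{i\int_0^t\psi(v,X_v)\,\mathrm dv+i\int_0^t\zeta_v\cdot\mathrm dB_v\Big\}.$$

*Let $U^n$ be the function $U$ of Section 5 for the coefficients $(S_n\sigma,S_nb)$. Then, for all large $n$,*

$$|Ee_1-EU^n_0(x)|\le C2^{-\varepsilon n}.$$

**Proof.** Write $r,h,\ell$ for $r_n,h_n,\ell_n$, and let $\Phi,U,V$ correspond to $(S_n\sigma,S_nb)$. Put $G(t)=E[e_tV_t(X_t)]$, so that $G(1)=Ee_1$ and $G(0)=EU_0(x)$. Divide $I$ into equal intervals of length in $[h/2,h]$, and let $[s,t]$ be one of them.

*Step 1: the local error.* Let $Y_v=\Phi_{s,v}(X_s)$ and $Y'=S_n\sigma(Y)$. Proposition 4.6 applies to both $X$ and $Y$, and $|\sigma-S_n\sigma|_\infty\le Cr^\gamma$. Hence, for all $p$ and all $v\in[s,t]$,

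$$\|X_v-Y_v\|_p\le Cr^{1+\kappa},\qquad\|X'_v-Y'_v\|_p\le Cr^\kappa.\tag{6.1}$$

By (5.1), (6.1) and the Lipschitz continuity of $\psi$,

$$G(t)-G(s)=E\big[e_t\big(V_t(X_t)-V_t(Y_t)\big)\big]+O(hr).\tag{6.2}$$

The equations for $X$ and $Y$ give $X_t-Y_t=A+A'$, where

$$A=\sum_{j>n}\mathcal I^X_{s,t}(\Delta_j\sigma,\Delta_jb),\qquad A'=\mathcal I^X_{s,t}(S_n\sigma,S_nb)-\mathcal I^Y_{s,t}(S_n\sigma,S_nb).$$

Since $t-s\ge h/2\ge h_{n+1}$, we can apply (4.7) to $A$. To $A'$ we apply (4.3), (4.5) and (6.1). We obtain

$$\|A\|_2\le Cr^{1+\kappa+7\varepsilon},\qquad\|A'\|_2\le Cr^{1+\gamma+\theta\kappa}\le Chr^{9\varepsilon}.\tag{6.3}$$

By (6.1), (6.2) and Theorem 5.1, every interval satisfies $|G(t)-G(s)|\le Cr^{1+\kappa}$. At most $Cr^{-3\varepsilon}$ intervals have $s<\ell$, and together they contribute at most $Cr$. It therefore suffices to prove that

$$|G(t)-G(s)|\le Chr^\varepsilon\qquad\text{if }w\triangleq s-\ell\ge0.\tag{6.4}$$

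*Step 2: linearization at an earlier point.* Define

$$Z=e_w\,\nabla S_nU_t(X_w),\qquad\bar Z=E_tZ=e_w\,\nabla S_nV_t(X_w).$$

Then $|Z|\le C/r$ because $|U_t|=1$, while $\|\bar Z\|_2\le C$ by Theorem 5.1.

The variables $e_t-e_w$, $X_t-X_w$ and $Y_t-X_w$ are $O(r^{1-\varepsilon})$ in every $L^p$. By Theorem 5.1, the $(\kappa-5\varepsilon)$-Hölder norm of $\nabla V_t$ is $O(1)$ in every $L^p$, and so $|\nabla V_t-\nabla S_nV_t|_\infty$ is $O(r^{\kappa-5\varepsilon})$. It follows that

$$\Big\|e_t\int_0^1\nabla V_t\big(Y_t+\lambda(X_t-Y_t)\big)\,\mathrm d\lambda-\bar Z\Big\|_2\le Cr^{\kappa-6\varepsilon}.$$

Note that $r^{\kappa-6\varepsilon}r^{1+\kappa+7\varepsilon}=hr^\varepsilon$. Together with (6.2) and (6.3), this gives

$$G(t)-G(s)=E[\bar Z\cdot A]+O(hr^\varepsilon).\tag{6.5}$$

*Step 3: cancellation.* For each $j>n$, divide $[s,t]$ into at most $2h/h_j$ intervals $[u,v]$ of length at most $h_j$. On each of them, write $\mathcal I^X_{u,v}(\Delta_j\sigma,\Delta_jb)=J+J'$ as in Lemma 4.3.

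The variable $Z$ is determined by $\mathcal F_w$ and the increments of $B$ after $t$. Since $w\le u-\ell_j$ and $u\le t$, it is $\mathcal G_{u-\ell_j,u}$-measurable. Since $J$ is $\mathcal F_t$-measurable,

$$|E[\bar Z\cdot J]|=|E[Z\cdot J]|=\big|E\big[Z\cdot E[J\,|\,\mathcal G_{u-\ell_j,u}]\big]\big|\le C_Nr^{-1}r_j^N\le Ch_jr_j^{7\varepsilon}$$

for $N$ large. Moreover, $|E[\bar Z\cdot J']|\le\|\bar Z\|_2\|J'\|_2\le Ch_jr_j^{7\varepsilon}$. Summing over the intervals and over $j>n$ gives $|E[\bar Z\cdot A]|\le Chr^{7\varepsilon}$. With (6.5), this proves (6.4). $\square$

We can now prove our main theorem.

**Theorem 6.2.** *Let $H\in(\frac13,1)$, assume H1, and let $x\in\mathbb R^d$.*

(i) *Equation (1.1) has a weak solution.*

(ii) *All weak solutions $(X,B)$ have the same law on $C(I;\mathbb R^{d+m})$.*

(iii) *Let $(\sigma^k,b^k)$ satisfy H1 with fixed constants and converge to $(\sigma,b)$ as tempered distributions, and let $x^k\to x$. Then the corresponding weak solutions converge in law to $(X,B)$.*

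**Proof.** *Uniqueness.* The number $EU_0^n(x)$ depends only on the law of an fBM. By Lemma 6.1, $Ee_1$ is therefore the same for all weak solutions. Let $\psi(v,y)$ tend to $\xi_v\cdot y$ through smooth cutoffs, where $\xi\in C^\infty(I;\mathbb R^d)$. By dominated convergence,

$$E\exp\Big\{i\int_0^1\xi_v\cdot X_v\,\mathrm dv+i\int_0^1\zeta_v\cdot\mathrm dB_v\Big\}$$

is the same for all weak solutions. These numbers determine the law of $(X,B)$.

*Existence and continuity.* Let $(\sigma^k,b^k,x^k)$ be as in (iii), and suppose that $(X^k,B^k)$ are corresponding weak solutions, with underlying Brownian motions $W^k$. We show that their laws are tight and that every limit point is a weak solution of (1.1). Applied to the smooth coefficients $(S_k\sigma,S_kb)$, this proves (i). Combined with (ii), it then proves (iii).

Proposition 4.6 gives $\|X^k_{s,t}\|_p\le C(t-s)^H$ for all $p$. Hence $(X^k,W^k,B^k,\mathbb B^k)$ is tight in the uniform topology. Let $(X,W,B,\mathbb B)$ be a limit in law along a subsequence. The law of the last three components does not depend on $k$, so $B$ and $\mathbb B$ are the usual functionals of $W$. The independence of $(W_{s,t})_{t\ge s}$ from $(X,W)|_{[0,s]}$ passes to the limit. Thus $B$ is an fBM for the completed filtration generated by $(X,W)$.

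By the uniform bounds, $\sigma^k\to\sigma$ locally uniformly. For fixed $n$, we also have $(S_n\sigma^k,S_nb^k)\to(S_n\sigma,S_nb)$ locally uniformly, with all derivatives. Fatou's lemma now gives (4.9) for $X$.

Let $t\ge h_n$ and let $\pi$ be a partition of $[0,t]$. By (4.7), Lemma 4.2 and Proposition 4.6,

$$\Big\|X^k_t-x^k-\int_0^tS_nb^k(X^k_v)\,\mathrm dv-\sum_{[u,v]\in\pi}\Xi^{X^k}_{u,v}\Big\|_2\le Cr_n^{7\varepsilon}+C_n|\pi|^{\mu-1}$$

uniformly in $k$, where $\Xi^{X^k}$ is formed with $g=S_n\sigma^k$. By Fatou's lemma, the same inequality holds for the limit. Letting $|\pi|\to0$ and then $n\to\infty$ gives $X_t=x+\mathcal I^X_{0,t}(\sigma,b)$. $\square$

In the Young regime, the theorem can be stated without Definition 4.5.

**Corollary 6.3.** *Let $H>\frac12$. Let $\sigma$ be bounded, uniformly elliptic and Hölder continuous of order $\gamma'>\frac1H-1$, and let $b$ be bounded and Borel. Consider pairs $(X,B)$ in which $B$ is an $\mathbb F$-fBM, $X$ is adapted with paths Hölder of every order below $H$, and (1.1) holds with Young and Lebesgue integrals. Such pairs exist, and they all have the same law.*

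**Proof.** We may take $\gamma'<1$. Assumption H1 holds, so it suffices to show that these pairs are exactly the weak solutions.

Choose $\beta<H$ with $\beta(1+\gamma')>1$. For a pair as in the statement, Young's estimate gives

$$|X_{s,t}-\sigma(X_s)B_{s,t}|\le C\big(1+[B]_\beta[X]_\beta^{\gamma'}\big)(t-s).$$

Since $\gamma'<1$, it follows that $[X]_\beta$ is bounded by a polynomial in $[B]_\beta$, and hence (4.9) holds. Conversely, weak solutions have the required path regularity by Proposition 4.6 and Kolmogorov's criterion.

It remains to identify the integrals for an adapted process with both properties. Since $2H>1$, $\mathcal I^X(S_n\sigma,0)$ is a Young integral. It converges to the Young integral of $\sigma(X)$, because $S_n\sigma\to\sigma$ in every Hölder norm of order below $\gamma'$.

For $f\in C_c^\infty$, (4.8) and Bernstein's inequality give

$$\Big|E\int_0^1f(X_s)\,\mathrm ds\Big|\le C|f|_{\gamma-2\kappa}\le C|f|_{L^{p_0}(\mathbb R^d)}$$

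for some finite $p_0$. The mean occupation measure of $X$ is therefore absolutely continuous. Since $S_nb\to b$ boundedly and almost everywhere, $\mathcal I^X(0,b)$ is the Lebesgue integral of $b(X)$. $\square$

## 7. Optimality of the exponents

Let $d=m=2$ and $x=0$. In this section, superscripts denote coordinates. For small $r>0$, put $\mathbf e_r(y)=(\cos(y^1/r),\sin(y^1/r))^*$, and consider the two smooth equations

$$\mathrm dX=\mathrm dB+r^\kappa\mathbf e_r(X)\,\mathrm dB^2,\tag{7.1}$$

$$\mathrm dX=\mathrm dB+r^{-\kappa}\mathbf e_r(X)\,\mathrm dt.\tag{7.2}$$

In (7.1) there is no drift. The diffusion coefficient is uniformly elliptic, is bounded in $\mathcal C^\kappa$, and tends to $\mathrm{Id}$ in $\mathcal C^\alpha$ for every $\alpha<\kappa$. In (7.2) the noise is additive. The drift is bounded in $\mathcal C^{-\kappa}$ and tends to $0$ in $\mathcal C^\alpha$ for every $\alpha<-\kappa$.

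**Theorem 7.1.** *Let $H\in(\frac13,1)$. For each of (7.1) and (7.2), there is a sequence $r\to0$ along which $X_1^2$ is bounded in $L^2$ and $EX^2_1$ tends to a strictly positive limit. In particular, $X$ does not converge in law to $B$.*

Thus Theorem 6.2(iii) fails if either exponent in H1 is replaced by its critical value or by anything smaller. For Brownian and stable additive noise, the role of the corresponding drift threshold is known from [17]. Our computation resembles the weak disorder expansion of Lyapunov exponents [22].

**Proof.** *Step 1: rescaling.* Put $T=r^{-1/H}$ and $a=r^\kappa$, so that $ra^2T=1$. The process $\beta_t=r^{-1}B_{t/T}$ is an fBM. Below, $\mathcal F$ and $\mathcal G$ refer to its natural filtration. Let $D=\beta^2$ in case (7.1) and $D_t=t$ in case (7.2), and define

$$Z_t=\int_0^te^{i\beta^1_s}\,\mathrm dD_s,\qquad(\vartheta_t,\chi_t)=r^{-1}X_{t/T}-\beta_t.$$

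The complex path $Z$ has a canonical geometric lift, and

$$\mathrm d\vartheta=a\operatorname{Re}(e^{i\vartheta}\,\mathrm dZ),\qquad\mathrm d\chi=a\operatorname{Im}(e^{i\vartheta}\,\mathrm dZ).\tag{7.3}$$

Indeed, this is clear for piecewise linear noise and passes to the limit. We must study $X_1^2-B_1^2=r\chi_T$.

*Step 2: the size of $Z$.* For $u\le v$, the variable $e^{-i\beta^1_u}Z_{u,v}$ is a function of the increments of $\beta$ on $[u,v]$, and it has the law of $Z_{v-u}$. By Lemma 3.1 and scaling,

$$\big|E\big[e^{ik\beta^1_{s,u}}\,\big|\,\mathcal G_{s,u}\big]\big|\le e^{-c(u-s)^{2H}},\qquad k=1,2.\tag{7.4}$$

Hence $\|E_{k-l}Z_{k,k+1}\|_4\le Ce^{-cl^{2H}}$ for integers $0\le l\le k$. Write $Z_{k,k+1}$ as its mean plus $\sum_{l=0}^k(E_{k+1-l}-E_{k-l})Z_{k,k+1}$, and apply Burkholder's inequality in $k$ for each $l$. This gives the first of the following estimates, for integers $L\ge1$:

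$$\|Z_L\|_4\le C\sqrt L,\qquad E|Z_L|^2=c_0L+O(1).\tag{7.5}$$

The second holds because $E[Z_{k,k+1}\overline{Z_{l,l+1}}]$ depends only on $k-l$ and decays faster than any power, by (7.4).

We claim that $c_0>0$. The function

$$S(\lambda)\triangleq\lim_{L\to\infty}\frac1LE\Big|\int_0^Le^{i\beta^1_t-i\lambda t}\,\mathrm dt\Big|^2=\int_{\mathbb R}e^{-i\lambda t-|t|^{2H}/2}\,\mathrm dt$$

is continuous and nonnegative, with $S(0)>0$. In case (7.2), $c_0=S(0)$. In case (7.1), apply (2.1) conditionally on $\beta^1$ to the piecewise linear approximations of $Z_L$, which converge in $L^2$. Two applications of Fatou's lemma give $c_0\ge c\int S(\lambda)|\lambda|^{1-2H}\mathrm d\lambda>0$.

*Step 3: a second order expansion.* Choose $r$ so that $T=NL$, where $L\to\infty$ through even integers and $N=L^{k_0}$. Since $a=T^{-H\kappa}$, we can fix the integer $k_0$ so large that $aL^2\to0$.

Let $\varrho\in(2\vee\frac1H,3)$. On each interval $[k,k+1]$, the lift of $Z$ is a rotation of a copy of its lift on $[0,1]$, whose homogeneous $\varrho$-variation norm has all moments. By subadditivity, the norm on an interval of length $2L$ is $O(L)$ in every $L^p$.

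For $C_b^\infty$ vector fields, the error of the second order Euler expansion is at most a constant times the cube of the $\varrho$-variation norm of the driver ([13], Corollary 10.15). We apply this to (7.3), with driver $aZ$. Since $\partial_\vartheta\operatorname{Im}(e^{i\vartheta}z)=\operatorname{Re}(e^{i\vartheta}z)$ and the lift is geometric, the second order term for $\chi$ is a square. For $0\le t-s\le2L$ we obtain, in $L^2$,

$$\chi_{s,t}=a\operatorname{Im}(e^{i\vartheta_s}Z_{s,t})+\frac{a^2}2\big(\operatorname{Re}(e^{i\vartheta_s}Z_{s,t})\big)^2+O(a^3L^3).\tag{7.6}$$

In particular, $r\chi_L\to0$ in $L^2$.

For $1\le k<N$, put $w=(k-1)L$, $z=w+L/2$, $u=kL$ and $v=(k+1)L$. Subtract (7.6) on $[w,u]$ from (7.6) on $[w,v]$, and use $2(\operatorname{Re}y)^2=|y|^2+\operatorname{Re}y^2$. This gives

$$\chi_{u,v}=P_k+\frac{a^2}4Q_k+O(a^3L^3),\qquad Q_k=|Z_{w,v}|^2-|Z_{w,u}|^2,$$

where

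$$P_k=a\operatorname{Im}(e^{i\vartheta_w}Z_{u,v})+\frac{a^2}4\operatorname{Re}\big[e^{2i\vartheta_w}(2Z_{w,z}+2Z_{z,u}+Z_{u,v})Z_{u,v}\big].$$

*Step 4: summation.* Both $Z_{u,v}$ and $Z_{w,z}Z_{u,v}$ equal $e^{i\beta^1_{z,u}}$ times a $\mathcal G_{z,u}$-measurable variable. Likewise, $(2Z_{z,u}+Z_{u,v})Z_{u,v}$ equals $e^{2i\beta^1_{w,z}}$ times a $\mathcal G_{w,z}$-measurable variable. By (7.4) and (7.5),

$$\|P_k\|_2\le Ca\sqrt L,\qquad\|E_wP_k\|_2\le Ce^{-cL^{2H}}.$$

The variables $P_k-E_wP_k$ are orthogonal along even $k$ and along odd $k$. Therefore

$$r\Big\|\sum_kP_k\Big\|_2\le Cra\sqrt T+CNe^{-cL^{2H}}=C\sqrt r+o(1).$$

The remainders contribute $O(rNa^3L^3)=O(aL^2)=o(1)$. Since $ra^2=1/T$, we conclude that, in $L^2$,

$$X_1^2=B_1^2+\frac1{4T}\sum_{k=1}^{N-1}Q_k+o(1).$$

By (7.5), $\|Q_k\|_2\le CL$ and $EQ_k=c_0L+O(1)$. Hence $X_1^2$ is bounded in $L^2$ and $EX_1^2\to c_0/4>0$. By uniform integrability, $X_1^2$ cannot converge in law to the centered variable $B_1^2$. $\square$

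## References

[1] Anzeletti, L., Richard, A. and Tanré, E. (2023). Regularisation by fractional noise for one-dimensional differential equations with distributional drift. *Electron. J. Probab.* **28**.

[2] Bahouri, H., Chemin, J.-Y. and Danchin, R. (2011). *Fourier Analysis and Nonlinear Partial Differential Equations*. Springer.

[3] Butkovsky, O. and Mytnik, L. (2024). Weak uniqueness for singular stochastic equations. Preprint.

[4] Cass, T., Litterer, C. and Lyons, T. (2013). Integrability and tail estimates for Gaussian rough differential equations. *Ann. Probab.* **41** 3026–3050.

[5] Catellier, R. and Gubinelli, M. (2016). Averaging along irregular curves and regularisation of ODEs. *Stochastic Process. Appl.* **126** 2323–2366.

[6] Coutin, L. and Qian, Z. (2002). Stochastic analysis, rough path analysis and fractional Brownian motions. *Probab. Theory Related Fields* **122** 108–140.

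[7] Dareiotis, K. and Gerencsér, M. (2024). Path-by-path regularisation through multiplicative noise in rough, Young, and ordinary differential equations. *Ann. Probab.* **52**.

[8] Dareiotis, K., Gerencsér, M., Lê, K. and Ling, C. (2024). Regularisation by Gaussian rough path lifts of fractional Brownian motions. Preprint.

[9] Davie, A.M. (2008). Differential equations driven by rough paths: An approach via discrete approximation. *Appl. Math. Res. Express*.

[10] Debussche, A. and Romito, M. (2014). Existence of densities for the 3D Navier–Stokes equations driven by Gaussian noise. *Probab. Theory Related Fields* **158** 575–596.

[11] Decreusefond, L. and Üstünel, A.S. (1999). Stochastic analysis of the fractional Brownian motion. *Potential Anal.* **10** 177–214.

[12] Friz, P.K. and Hairer, M. (2020). *A Course on Rough Paths*, 2nd ed. Springer.

[13] Friz, P.K. and Victoir, N.B. (2010). *Multidimensional Stochastic Processes as Rough Paths*. Cambridge Univ. Press.

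[14] Galeati, L. and Gerencsér, M. (2022). Solution theory of fractional SDEs in complete subcritical regimes. arXiv:2207.03475.

[15] Hess-Childs, E. and Rowan, K. (2026). Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

[16] Jien, Y.-J. and Ma, J. (2009). Stochastic differential equations driven by fractional Brownian motions. *Bernoulli* **15** 846–870.

[17] Kremp, H. and Perkowski, N. (2023). Rough weak solutions for singular Lévy SDEs. Preprint.

[18] Lê, K. (2020). A stochastic sewing lemma and applications. *Electron. J. Probab.* **25**.

[19] Lyons, T. (1998). Differential equations driven by rough signals. *Rev. Mat. Iberoamericana* **14** 215–310.

[20] Matsuda, T. and Mayorcas, A. (2023). Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion. Preprint.

[21] Matsuda, T. and Perkowski, N. (2024). An extension of the stochastic sewing lemma and applications to fractional stochastic calculus. *Forum Math. Sigma* **12**.

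[22] Pastur, L. and Figotin, A. (1992). *Spectra of Random and Almost-Periodic Operators*. Springer.

[23] Pitt, L.D. (1978). Local times for Gaussian vector fields. *Indiana Univ. Math. J.* **27** 309–330.

[24] Stroock, D.W. and Varadhan, S.R.S. (1979). *Multidimensional Diffusion Processes*. Springer.

[25] Weak uniqueness for singular SDEs driven by additive fractional noise: The range $H>1/2$ and the time-inhomogeneous setting (2026). arXiv:2612.32226.
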